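\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\nn}{\mathsf n}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lec}{\lesssim}
\newcommand{\oO}{\overline{\Omega}}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathfrak B}
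\newcommand{\en}[1]{[\![#1]\!]}
\newcommand{\step}[1]{\medskip\noindent\texttt{Step~#1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Controllability of ideal MHD by a mechanical force]{Exact controllability of the incompressible ideal MHD system by a localized mechanical force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible ideal MHD system in a smooth bounded domain of dimension two or three, or on the torus, when the only control is a force in the momentum equation. The force is supported in an arbitrarily small open set which meets each component of the boundary. We prove that a state $(v_1,b_1)$ can be reached from $(v_0,b_0)$, in any given time, if and only if $b_1$ is the image of $b_0$ under a volume-preserving diffeomorphism isotopic to the identity. Thus Alfv\'en's frozen-in law is the only obstruction to exact controllability. In fact, we prescribe exactly both the final velocity and the final position of every fluid particle. The data are of arbitrary size, there is no loss of Sobolev regularity, and the condition on the control region is necessary.
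\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

Let $d\in\{2,3\}$, let $\Omega\subset\R^d$ be a bounded domain with smooth boundary or let $\Omega=\T^d$, and let $\omega\subset\oO$ be nonempty and relatively open. We consider the ideal magnetohydrodynamic (MHD) system
\begin{equation}\label{mhd}
\begin{split}
\p_t v+v\cdot\na v-b\cdot\na b+\na p&=f,\\
\p_t b+v\cdot\na b-b\cdot\na v&=0,\\
\dv v=\dv b&=0\quad\text{in }\Omega,\\
v\cdot\nn=b\cdot\nn&=0\quad\text{on }\p\Omega,
\end{split}
\end{equation}
where $\nn$ is the outer unit normal. The force $f$ must vanish outside $\omega$, and it is the only control. We fix an integer $r\geq3$ and write
\[
\HH_k\coloneqq\{u\in H^k(\Omega;\R^d)\colon \dv u=0,\ u\cdot\nn=0\text{ on }\p\Omega\}.
\]
By a solution we mean a pair $(v,b)\in C([0,T];\HH_r\times\HH_r)$ satisfying \eqref{mhd}. It is determined by $f$ and its initial value; see \cite{S,Se} for the Cauchy problem. Our aim is to find all states which can be reached from a given one.

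For $b=0$ the answer is that every velocity can be reached. This is the content of the theorems of Coron \cite{C1} in 2D and Glass \cite{G} in 3D, which are stated for boundary controls and which answered a question of J.-L.~Lions \cite{L}. Both rely on Coron's return method \cite{C2}. For ideal MHD, Rissel and Wang \cite{RW} obtained controllability in a rectangle with an additional term in the induction equation. Kukavica, Novack and Vicol \cite{KNV} identified the flux condition under which this term can be dispensed with. Rissel \cite{R} treated curved planar domains, with boundary or interior controls, and Kukavica and O\.za\'nski \cite{KO} treated three-dimensional domains.

In all of these works the controls also act on the magnetic field, either through the boundary or through a source in the induction equation. This is essential to the proofs, which remove the field from the domain and then create the target field. For instance, in \cite{KO} the field is carried piece by piece into the control region and is cut off there. A problem with a force alone appears in \cite{R} as an intermediate step, but with no target for the field.

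With a force alone the field cannot be removed. Let $\eta$ denote the flow of $v$, that is, $\p_t\eta=v\circ\eta$ and $\eta(0)=\id$. The induction equation is equivalent to Alfv\'en's frozen-in law,
\begin{equation}\label{frozen}
b(t)=\eta(t)_*b_0,\qquad\text{where}\qquad \varphi_*u\coloneqq(u\cdot\na\varphi)\circ\varphi^{-1}.
\end{equation}
Hence no force can change the fluxes, the helicity, or the way in which the field lines are knotted and linked. These invariants are the subject of topological MHD; see \cite{AK,M}. The natural counterpart of the Coron--Glass theorem is therefore the question whether \eqref{frozen} is the \emph{only} restriction on the reachable states. We show that it is.

Let $\DD^r$ be the group of $C^1$ diffeomorphisms $\varphi$ of $\oO$ which belong to $H^r$ and satisfy $\det\na\varphi=1$. Let $\DD_0^r\subset\DD^r$ be the set of time-one maps of vector fields in $C([0,1];\HH_r)$. Since $\DD^r$ is a Hilbert manifold \cite{EM}, this set is the connected component of the identity.

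\begin{theorem}[Main result: exact control of the velocity and of all particles]\label{T01}
Suppose that $\omega$ meets every connected component of $\p\Omega$. Let $T>0$ and $v_0,v_1,b_0\in\HH_r$, and let $\varphi\in\DD_0^r$ be such that $\varphi_*b_0\in H^r$. Then there exists $f\in C([0,T];H^r)$, with compact support in $\omega\times(0,T)$, such that the solution of \eqref{mhd} with initial state $(v_0,b_0)$ exists on $[0,T]$ and satisfies
\[
v(T)=v_1,\qquad \eta(T)=\varphi,\qquad b(T)=\varphi_*b_0 .
\]
\end{theorem}

The flow of any solution takes values in $\DD_0^r$. Together with \eqref{frozen}, the theorem thus determines the reachable set.

\begin{corollary}[The reachable set]\label{cor_main}
Let $\omega$ be as in Theorem~\ref{T01}, let $T>0$, and let $v_0,b_0,v_1,b_1\in\HH_r$. A force $f\in C([0,T];H^r)$ supported in $\omega$ which steers $(v_0,b_0)$ to $(v_1,b_1)$ in time $T$ exists if and only if $b_1=\varphi_*b_0$ for some $\varphi\in\DD_0^r$.
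\end{corollary}

On the torus $\omega$ is arbitrary. In a ball or a solid torus it can be any neighbourhood of a single boundary point. The condition on $\omega$ cannot be dropped (Proposition~\ref{prop_nec}). We also note that $\varphi_*b_0$ is in general only in $H^{r-1}$, and that the assumption $\varphi_*b_0\in H^r$ says precisely that the target lies in the state space. For smooth data the theorem applies with any $r$, but we do not claim that the force can be taken in $C^\infty$.

We mention three consequences. First, if a magnetohydrostatic equilibrium is isotopic to $b_0$, then the fluid can be brought to rest at this equilibrium in finite time, after which the force is switched off. In the relaxation scheme of Moffatt \cite{M}, in contrast, equilibria arise only as limits for $t\to\infty$. Second, any rearrangement of the field by an isotopy, such as the stretch--twist--fold operation of dynamo theory \cite{AK}, is realized exactly by a solution of the full system, with the Lorentz force included. Third, the boundary controllability of \cite{KO} follows in a few lines, for smooth domains and fields of zero flux (Corollary~\ref{cor_bdry}).

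Theorem~\ref{T01} is also a statement of Lagrangian controllability. In this direction, Glass and Horsin \cite{GH1,GH2} proved that boundary controls can move a patch of a perfect fluid approximately onto a given patch of the same volume. Liao, Sueur and Zhang \cite{LSZ} proved approximate null and Lagrangian controllability for viscous non-resistive MHD. Our setting differs from that of \cite{GH1,GH2} in that the particles are allowed to pass through the control region. In return, the whole flow map is prescribed, and it is attained exactly.

There are three difficulties. (1) The field is present at all times, so the Lorentz force acts in all of $\Omega$, and Alfv\'en waves carry every correction out of $\omega$. (2) The target $b(T)=\varphi_*b_0$ is a nonlinear constraint which costs one derivative of $\eta$. (3) By scaling we can make $b$ small, but \eqref{mhd} is still not a small perturbation of the Euler equations, because $b$ multiplies the highest derivatives.

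We work with the Lagrangian form of \eqref{mhd}, which goes back to Newcomb \cite{N},
\[
\p_t^2\eta-(b_0\cdot\na)^2\eta+\na p\circ\eta=f\circ\eta .
\]
As in the work of Ebin and Marsden \cite{EM} on the Euler equations, the pressure term is a smooth function of $\eta$, $\p_t\eta$ and $b_0\cdot\na\eta$ in $H^r$. The system is therefore a \emph{semilinear} wave equation along the field lines, which resolves~(2). We use a return flow, in the spirit of \cite{C1,G,KO}, which brings each piece of the fluid into $\omega$, pauses, and brings it back. Given a control, we compare the solution starting from the initial state with the solution ending at the target, and we pass from the first to the second on each piece during its pause. This is where (1) and (3) are dealt with. The Alfv\'en operator has small commutators with the cutoff functions, so it produces an error which is small. The pressure produces an error which is not small, but is \emph{one derivative smoother}. On such errors the Alfv\'en operator is a small perturbation, and we remove them using the linearized Euler equations. In this way the distance to the target is halved, and we conclude by iteration, as in the open mapping theorem of Graves \cite{Gr}.

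Section~\ref{sec_prelims} collects the tools. In Section~\ref{sec_proof} we prove Theorem~\ref{T01} in six steps, and then we prove the lemmas used in these steps. Section~\ref{sec_compl} concerns the condition on $\omega$, the size of the force, and boundary controls.

\section{Preliminaries}\label{sec_prelims}

We write $\|\cdot\|_k$ for the norm of $H^k(\Omega)$. For a function of $(x,t)$, the same symbol denotes the maximum over $t$, unless a time is indicated. The matrix $\na u$ has entries $\p_ju_i$, so that $w\cdot\na u=(\na u)w$. We fix a smooth function $\varrho$ on $\R^d$ with $\varrho=0$ and $\na\varrho=\nn$ on $\p\Omega$, and we set $\nn\coloneqq\na\varrho$ everywhere. Other smooth functions on $\oO$ are extended smoothly to $\R^d$ when needed. On the torus all boundary terms are to be omitted.

Since $r\geq3$, the space $H^{r-1}$ is an algebra and $H^r\subset C^1(\oO)$. We use the following facts from \cite{EM,BB}. The group $\DD^r$ is a topological group, the map $(u,\psi)\mapsto u\circ\psi$ is continuous from $H^r\times\DD^r$ to $H^r$, and composition and inversion take bounded sets to bounded sets. The flow of a field $V\in C([0,1];\HH_r)$ belongs to $C([0,1];\DD^r)$ and depends continuously on $V$. Composing with the flow, one finds that the solution of $\p_ty+V\cdot\na y=g$ satisfies
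\begin{equation}\label{transport}
\|y(t)\|_r\leq C\|y(s)\|_r+C\Big|\int_s^t\|g(t')\|_r\,dt'\Big|,\qquad s,t\in[0,1],
\end{equation}
where $C$ depends on $\|V\|_r$. If $\varphi\in\DD^r$ is smooth, then $\varphi_*$ is an isomorphism of each $\HH_k$, and we denote its inverse by $\varphi^*$.

Let $\KK\coloneqq\{h\in\HH_1\colon\curl h=0\}$. This space is finite-dimensional, and its elements are harmonic in $\Omega$ and smooth up to the boundary. We fix a basis $(h_j)$ of $\KK$ and recall two standard results of Hodge theory; see \cite[Chapters~2 and~3]{Sc}.

\begin{lemma}[Div-curl estimate and vector potentials]\label{L_hodge}
Let $k\geq1$.
\begin{enumerate}
\item[(i)] For $u\in H^k$ we have
$\|u\|_k\lec\|\dv u\|_{k-1}+\|\curl u\|_{k-1}+\|u\cdot\nn\|_{H^{k-1/2}(\p\Omega)}+\sum_j|\int_\Omega u\cdot h_j|$.
\item[(ii)] If $u\in\HH_k$ is orthogonal to $\KK$ in $L^2$, then $u=\curl a$, where $a\times\nn=0$ on $\p\Omega$ and $\|a\|_{k+1}\lec\|u\|_k$. Conversely, if $a\in H^{k+1}$ and $a\times\nn=0$ on $\p\Omega$, then $\curl a\in\HH_k$.
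\end{enumerate}
For $d=2$ the potential $a$ is a scalar, $\curl a=\na^\perp a$, and $a\times\nn=0$ means $a=0$.
\end{lemma}

Let $P$ be the Leray projection and $P^\perp\coloneqq I-P$. Both are bounded on each $H^k$. For $u,u'\in\HH_r$ we set $Q(u,u')\coloneqq P^\perp(u\cdot\na u')$. Then $Q(u,u')=\na q$, where
\begin{equation}\label{def_Q}
\Delta q=\tr(\na u\,\na u')\quad\text{in }\Omega,\qquad \p_\nn q=-(u\cdot\na\nn)\cdot u'\quad\text{on }\p\Omega .
\end{equation}
Hence $Q$ is symmetric and $\|Q(u,u')\|_r\lec\|u\|_r\|u'\|_r$.

\begin{lemma}[Commutator with a cutoff]\label{L_comm}
If $\chi\in C^\infty(\oO)$ is a scalar function, then $[P,\chi]$ is bounded from $H^r$ to $H^{r+1}$, with norm controlled by $\|\chi\|_{C^{r+2}}$.
\end{lemma}

\begin{proof}
Write $u=Pu+\na q$, where $\int q=0$. Then
\[
[P,\chi]u=P(\chi\na q)-P^\perp(\chi Pu)=-P(q\na\chi)-\na q',
\]
where $\Delta q'=\na\chi\cdot Pu$ and $\p_\nn q'=0$. Both $q$ and $\na q'$ are bounded in $H^{r+1}$ by $\|u\|_r$.
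\end{proof}

\subsection{The pressure in Lagrangian variables}
The next lemma is a version of the smoothness theorem of Ebin and Marsden \cite{EM}. We state it on an open subset of a linear space, which spares us the use of charts on $\DD^r$.

\begin{lemma}\label{L_EM}
On a neighbourhood of $0$ in $H^r(\Omega;\R^d)$ there are smooth maps $\theta\mapsto P_\theta^\perp$ and $\theta\mapsto Q_\theta$, with values in the bounded linear and bilinear operators on $H^r$ respectively, such that, if $\psi=\id+\theta\in\DD^r$, then
\[
P_\theta^\perp(u\circ\psi)=(P^\perp u)\circ\psi\quad\text{for }u\in H^r,\qquad
Q_\theta(u\circ\psi,u\circ\psi)=Q(u,u)\circ\psi\quad\text{for }u\in\HH_r .
\]
\end{lemma}

\begin{proof}
For small $\theta$, set $\psi\coloneqq\id+\theta$ and $\na_\theta y\coloneqq\na y\,(I+\na\theta)^{-1}$. Let $\dv_\theta y$ and $\curl_\theta y$ be the divergence and curl formed from this matrix, and put
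\[
A_\theta y\coloneqq\Big(\dv_\theta y,\ \curl_\theta y,\ (y\cdot(\nn\circ\psi))|_{\p\Omega},\ \Big(\int_\Omega y\cdot(h_j\circ\psi)\Big)_j\Big).
\]
This is a bounded operator from $H^r$ to the Hilbert space $H^{r-1}\times H^{r-1}\times H^{r-1/2}(\p\Omega)\times\R^{\dim\KK}$. It depends smoothly on $\theta$, because $H^{r-1}$ is an algebra and $\theta\mapsto g\circ(\id+\theta)$ is smooth on $H^r$ for smooth $g$. By Lemma~\ref{L_hodge}(i), $A_0$ has a bounded left inverse $\Lambda$. Then $\Lambda_\theta\coloneqq(\Lambda A_\theta)^{-1}\Lambda$ is a left inverse of $A_\theta$, smooth in $\theta$ near $0$. We define
\begin{align*}
P_\theta^\perp y&\coloneqq\Lambda_\theta\big(\dv_\theta y,\ 0,\ (y\cdot(\nn\circ\psi))|_{\p\Omega},\ 0\big),\\
Q_\theta(y,y')&\coloneqq\Lambda_\theta\big(\tr(\na_\theta y\,\na_\theta y'),\ 0,\ -(((\na\nn)\circ\psi)y\cdot y')|_{\p\Omega},\ 0\big).
\end{align*}
Let $\psi\in\DD^r$. Then $\na_\theta(u\circ\psi)=(\na u)\circ\psi$, and $\psi$ preserves $\p\Omega$ and the volume. Moreover, gradients are curl-free and orthogonal to $\KK$. Hence, for $y=y'=u\circ\psi$, the arguments of $\Lambda_\theta$ above are $A_\theta((P^\perp u)\circ\psi)$ and, by \eqref{def_Q}, $A_\theta(Q(u,u)\circ\psi)$.
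\end{proof}

\section{Controllability}\label{sec_proof}

In this section we prove Theorem~\ref{T01}. Implicit constants depend only on $\Omega$, $\omega$ and $r$. In particular, they do not depend on the magnetic field.

\step{1} We reduce the theorem to the following local statement.

\begin{proposition}\label{prop_local}
There exists $\delta_0>0$ with the following property. Let $v_0,v_1,B\in\HH_r$ and $\varphi\in\DD^r$ satisfy
\begin{equation}\label{def_eps}
\varepsilon\coloneqq\|v_0\|_r+\|v_1\|_r+\|B\|_r+\|\varphi_*B\|_r+\|\varphi-\id\|_r\leq\delta_0 .
\end{equation}
Then there is $f\in C([0,1];H^r)$, with compact support in $\omega\times(0,1)$ and with $\|f\|_r\lec1$, such that the solution of \eqref{mhd} with initial state $(v_0,B)$ exists on $[0,1]$ and satisfies $v(1)=v_1$ and $\eta(1)=\varphi$.
\end{proposition}

Assume the proposition, and let $\varphi$ be as in Theorem~\ref{T01}. It is the time-one map of a field in $C([0,1];\HH_r)$. We approximate this field by a smooth one, whose time-one map $g$ satisfies $\|\varphi\circ g^{-1}-\id\|_r\leq\delta_0/2$. Subdividing the smooth flow in time, we obtain
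\[
\varphi=\varphi_N\circ\dots\circ\varphi_1,\qquad\|\varphi_j-\id\|_r\leq\delta_0/2,
\]
where $\varphi_N=\varphi\circ g^{-1}$ and the other factors are smooth. The fields $b^{(0)}\coloneqq b_0$ and $b^{(j)}\coloneqq(\varphi_j)_*b^{(j-1)}$ belong to $\HH_r$. For $j<N$ this holds by smoothness, and for $j=N$ by assumption. Set $v^{(0)}\coloneqq v_0$, $v^{(N)}\coloneqq v_1$, and $v^{(j)}\coloneqq0$ otherwise.

By inserting factors equal to $\id$, we can increase $N$ without increasing $\max_j\|b^{(j)}\|_r$. We may thus assume that $\lambda\coloneqq T/N$ is so small that Proposition~\ref{prop_local} applies, for each $j$, to $\lambda v^{(j-1)}$, $\lambda v^{(j)}$, $\lambda b^{(j-1)}$ and $\varphi_j$. Concatenation gives a solution $(\tilde v,\tilde b)$ on $[0,N]$, with a force $\tilde f$, which starts at $\lambda(v_0,b_0)$, has final velocity $\lambda v_1$, and has final flow map $\varphi$. Then
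\begin{equation}\label{scaling}
(v,b)(t)\coloneqq\lambda^{-1}(\tilde v,\tilde b)(t/\lambda),\qquad f(t)\coloneqq\lambda^{-2}\tilde f(t/\lambda)
\end{equation}
has the properties stated in Theorem~\ref{T01}. It remains to prove Proposition~\ref{prop_local}.

\step{2} (The return flow) We fix a relatively open set $\omega_0$ which meets each component of $\p\Omega$ and satisfies $\overline{\omega_0}\subset\omega$. We also fix an open ball $\BB$ with $\overline\BB\subset\omega_0\cap\Omega$. The following lemma is proved in Section~\ref{sec_return}.

\begin{lemma}[Return flow]\label{L_return}
There exist a compact interval $J\subset(0,1)$, vector fields $U,f_0\in C^\infty(\oO\times[0,1])$ vanishing for $t\notin J$, disjoint open intervals $I_0,\dots,I_M\subset J$, and functions $\chi_1,\dots,\chi_M\in C^\infty(\oO)$ with $\sum_i\chi_i=1$, such that:
\begin{enumerate}
\item[(i)] $U(t)\in\HH_r$ and $\p_tU+P(U\cdot\na U)=Pf_0$, and both $f_0$ and $\na U-(\na U)^T$ vanish outside $\BB$;
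\item[(ii)] the flow $\Phi$ of $U$ satisfies $\Phi(1)=\id$;
\item[(iii)] for $t\in I_i$ we have $U=f_0=0$ and $\Phi(t)=g_i$, where $g_0=\id$ and $g_i(\supp\chi_i)\subset\omega_0$ for $i\geq1$.
\end{enumerate}
\end{lemma}

We call the intervals $I_i$ the \emph{pauses}. Let $\tau_i(t)$ be a smooth function which increases from $0$ to $1$, with $\supp\tau_i'\subset I_i$. We define an operator $D$ and a cutoff function $\gamma$ by
\begin{equation}\label{def_gamma}
D\coloneqq\p_t+U\cdot\na,\qquad \gamma(\Phi(x,t),t)\coloneqq\sum_{i=1}^M\tau_i(t)\chi_i(x).
\end{equation}
Then $\gamma=0$ near $t=0$ and $\gamma=1$ near $t=1$, while $D\gamma$ is supported in $\omega_0\times\bigcup_iI_i$. Our controls will be taken from the Banach space
\[
\FF\coloneqq\{F\in C([0,1];H^r)\colon\supp F\subset\overline{\omega_0}\times J\}.
\]

\step{3} We write the system near the return flow as a semilinear wave equation.

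Fix $B\in\HH_r$ with $\|B\|_r\leq1$, and set
\[
B_t\coloneqq\Phi(t)_*B,\qquad X\coloneqq B_t\cdot\na .
\]
Then $\|B_t\|_r\lec\|B\|_r$ and $DB_t=B_t\cdot\na U$. After composition with $\Phi(t)$, the operators $D$ and $X$ become $\p_t$ and $B\cdot\na$. In particular, they commute. Let $\WW$ be the space of vector fields $\xi$ such that $\xi,D\xi,X\xi\in C([0,1];H^r)$, and put
\[
\en{\xi}_t\coloneqq\|\xi(t)\|_r+\|D\xi(t)\|_r+\|X\xi(t)\|_r,\qquad\en{\xi}\coloneqq\max_{t\in[0,1]}\en{\xi}_t .
\]

Let $F\in\FF$. An \emph{$F$-trajectory} consists of a solution $(v,b)$ of \eqref{mhd} on $[0,1]$ and a path $\eta\in C([0,1];\DD^r)$ such that, with $\psi\coloneqq\eta\circ\Phi^{-1}$,
\begin{equation}\label{def_traj}
\p_t\eta=v\circ\eta,\qquad b=\eta_*B,\qquad f=(f_0+F)\circ\psi^{-1}.
\end{equation}
Here we do not require that $\eta(0)=\id$. We denote a trajectory by $\theta\coloneqq\psi-\id$. The chain rule gives
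\begin{equation}\label{lagr_vb}
v\circ\psi=D\psi=U+D\theta,\qquad b\circ\psi=X\psi=B_t+X\theta,
\end{equation}
so that $\theta\in\WW$. It also gives $(\p_tv+v\cdot\na v)\circ\psi=D^2\psi$ and $(b\cdot\na b)\circ\psi=X^2\psi$. Since $\na p=P^\perp f-Q(v,v)+Q(b,b)$, Lemma~\ref{L_EM} shows that a small trajectory satisfies
\begin{equation}\label{wave}
D^2\theta-X^2\theta=XB_t+\NN(t;\theta,D\theta,B_t+X\theta,F),
\end{equation}
where
\[
\NN(t;\theta,u,\beta,F)\coloneqq(I-P_\theta^\perp)(f_0+F)+Q_\theta(U+u,U+u)-Q_\theta(\beta,\beta)-DU .
\]
The map $\NN(t;\cdot)$ is smooth from a neighbourhood of $0$ in $(H^r)^4$ to $H^r$, and its first two derivatives are bounded uniformly in $t$. It vanishes at $0$, because $DU=Pf_0+Q(U,U)$. The linear approximation of \eqref{wave} is given by the operator
\begin{equation}\label{def_L}
\begin{split}
\LL\xi&\coloneqq D^2\xi-X^2\xi-\TT(\xi,D\xi),\\
\TT(\xi,u)&\coloneqq\xi\cdot\na(DU)-P(\xi\cdot\na f_0)+2P^\perp\big((u-\xi\cdot\na U)\cdot\na U\big).
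\end{split}
\end{equation}
Note that $\TT$ is bounded on each $H^k\times H^k$, and that it vanishes during the pauses.

To describe error terms, we write $E=\OO(\sigma)$ if
\[
E=E_1+XE_2,\quad\text{where }E_1,E_2,DE_2\in C([0,1];H^r)\text{ and }\|E_1\|_r+\|E_2\|_r+\|DE_2\|_r\lec\sigma .
\]
The next three lemmas are proved in Section~\ref{sec_traj}.

\begin{lemma}[Energy estimate]\label{L_energy}
If $\xi\in\WW$ and $\LL\xi=\OO(\sigma)$, then $\en{\xi}\lec\en{\xi}_s+\sigma$ for every $s\in[0,1]$.
\end{lemma}

\begin{lemma}[Existence of trajectories]\label{L_exist}
Let $s\in\{0,1\}$, $\psi_s\in\DD^r$, $v_s\in\HH_r$ and $F\in\FF$. If
\[
\delta\coloneqq\|\psi_s-\id\|_r+\|v_s\|_r+\|(\psi_s)_*B\|_r+\|B\|_r+\|F\|_r
\]
is sufficiently small, then there is a unique $F$-trajectory with $\psi(s)=\psi_s$ and $v(s)=v_s$. It satisfies $\en{\theta}\lec\delta$.
\end{lemma}

\begin{lemma}[Difference of two trajectories]\label{L_diff}
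For $i=1,2$, let $\theta_i$ be an $F_i$-trajectory with $\|B\|_r+\en{\theta_i}+\|F_i\|_r\leq\delta$, where $\delta$ is sufficiently small. Set $\xi\coloneqq\theta_2-\theta_1$ and $F\coloneqq F_2-F_1$. Then, for all $s\in[0,1]$,
\begin{gather}
\|P^\perp\xi(s)\|_r+\|P^\perp(D\xi-\xi\cdot\na U)(s)\|_r\lec\delta\,\en{\xi}_s,\label{diff_constr}\\
\|\LL\xi-PF\|_r\lec\delta\,(\en{\xi}+\|F\|_r),\label{diff_eq}\\
\en{\xi}\lec\en{\xi}_s+\|F\|_r.\label{diff_lip}
\end{gather}
\end{lemma}

\step{4} We control the linearized problem when there is no magnetic field. We will need this at the higher level of regularity $H^{r+1}$. The proof is given in Section~\ref{sec_lin}.

\begin{lemma}[Linearized Euler equations]\label{L_lin}
Given $\xi_1,w_1\in\HH_{r+1}$, there exist $F\in\FF$ and $\xi$, with $\xi,D\xi\in C([0,1];H^{r+1})$, such that
\[
D^2\xi=\TT(\xi,D\xi)+PF,\qquad(\xi,D\xi)(0)=(0,0),\qquad(\xi,D\xi)(1)=(\xi_1,w_1),
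\]
and $\|F\|_r+\|\xi\|_{r+1}+\|D\xi\|_{r+1}\lec\|\xi_1\|_{r+1}+\|w_1\|_{r+1}$.
\end{lemma}

\step{5} We halve the distance to the target.

Let $v_0,v_1,B,\varphi$ and $\varepsilon$ be as in \eqref{def_eps}, and let $F\in\FF$ be such that $\delta\coloneqq\varepsilon+\|F\|_r$ is small. By Lemma~\ref{L_exist}, there is a \emph{forward} $F$-trajectory $\theta_F$, with $\psi(0)=\id$ and $v(0)=v_0$. There is also a \emph{backward} $F$-trajectory $\bar\theta_F$, with $\psi(1)=\varphi$ and $v(1)=v_1$. We set
\[
e(F)\coloneqq\en{\bar\theta_F-\theta_F}_1\lec\delta .
\]
By \eqref{lagr_vb}, the values of $\bar\theta_F$, $D\bar\theta_F$ and $X\bar\theta_F$ at $t=1$ do not depend on $F$. If $e(F)=0$, then the forward trajectory satisfies $\eta(1)=\varphi$ and $v(1)=v_1$. We claim that, if $\delta$ is sufficiently small, then there exists $F'\in\FF$ such that
\begin{equation}\label{claim}
\|F'-F\|_r\lec e(F)\qquad\text{and}\qquad e(F')\lec\delta\,e(F).
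\end{equation}
To prove this, write $e\coloneqq e(F)$ and $Z\coloneqq\bar\theta_F-\theta_F$. By Lemma~\ref{L_diff},
\begin{equation}\label{Z_bounds}
\en{Z}\lec e,\qquad\|\LL Z\|_r\lec\delta e .
\end{equation}

\step{5a} We pass from the forward to the backward trajectory during the pauses.

Set
\[
F^\sharp\coloneqq(D^2\gamma)Z+2(D\gamma)DZ .
\]
By the properties of $\gamma$, we have $F^\sharp\in\FF$ and $\|F^\sharp\|_r\lec e$. Since $\TT$ vanishes at the times when $D\gamma\neq0$, the product rule gives
\begin{equation}\label{product}
\LL(\gamma Z)=\gamma\LL Z+F^\sharp-(X\gamma)XZ-X\big((X\gamma)Z\big)+\big(\gamma\TT(Z,DZ)-\TT(\gamma Z,\gamma DZ)\big).
\end{equation}
The first term on the right is $\OO(\delta e)$ by \eqref{Z_bounds}. So are the third and fourth terms, because $X\gamma$ and $DX\gamma=XD\gamma$ are bounded in $H^r$ by $C\|B\|_r\leq C\delta$. By \eqref{def_L}, the last term is a sum of commutators $[P,\gamma]$ applied to smooth matrices times $Z$ and $DZ$. By Lemma~\ref{L_comm}, it is bounded in $C([0,1];H^{r+1})$ by $Ce$. Finally,
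\[
F^\sharp=PF^\sharp+\big([P^\perp,D^2\gamma]Z+2[P^\perp,D\gamma]DZ\big)+\big((D^2\gamma)P^\perp Z+2(D\gamma)P^\perp DZ\big).
\]
The first bracket is again bounded in $C([0,1];H^{r+1})$ by $Ce$. The second is $\OO(\delta e)$ by \eqref{diff_constr}, since $U=0$ during the pauses. Altogether,
\begin{equation}\label{first_corr}
\LL(\gamma Z)=PF^\sharp+K+\OO(\delta e),\qquad\text{where }K\in C([0,1];H^{r+1})\text{ and }\|K\|_{r+1}\lec e .
\end{equation}

\step{5b} We remove the smoother error $K$.

Let $Y$ solve
\[
D^2Y=\TT(Y,DY)+K,\qquad(Y,DY)(0)=(0,0).
\]
After composition with $\Phi$, this is a linear ODE in $H^{r+1}$ with bounded coefficients. Hence $\|Y\|_{r+1}+\|DY\|_{r+1}\lec e$. Let $\xi$ and $F^\flat$ be the solution and the control given by Lemma~\ref{L_lin} for the target
\begin{equation}\label{lin_target}
(\xi,D\xi)(1)=(PY,PDY)(1).
\end{equation}
Then $\|F^\flat\|_r+\|\xi\|_{r+1}+\|D\xi\|_{r+1}\lec e$. Thanks to the extra derivative, the field $V\coloneqq\xi-Y$ satisfies
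\begin{equation}\label{extra}
\|XV\|_r+\|DXV\|_r\lec\|B\|_r\big(\|V\|_{r+1}+\|DV\|_{r+1}\big)\lec\delta e .
\end{equation}
Thus $V\in\WW$ and $X^2V=\OO(\delta e)$, so that $\LL V=PF^\flat-K+\OO(\delta e)$. Adding \eqref{first_corr}, we obtain
\begin{equation}\label{second_corr}
\LL(\gamma Z+V)=P(F^\sharp+F^\flat)+\OO(\delta e),\qquad\en{\gamma Z+V}_0=0 .
\end{equation}

\step{5c} We estimate the new distance.

Let $F'\coloneqq F+F^\sharp+F^\flat$. This gives the first part of \eqref{claim}, and $\|F'\|_r\lec\delta$. The difference $\theta_{F'}-\theta_F$ has zero initial data. By \eqref{diff_lip} and \eqref{diff_eq}, it satisfies \eqref{second_corr} in place of $\gamma Z+V$. Hence Lemma~\ref{L_energy} gives
\[
\theta_{F'}-\theta_F=\gamma Z+V+R,\qquad\en{R}\lec\delta e .
\]
Let $Z'\coloneqq\bar\theta_{F'}-\theta_{F'}$. Since $\gamma=1$ near $t=1$, we have
\[
(Z',DZ',XZ')=-(V,DV,XV)-(R,DR,XR)\qquad\text{at }t=1 .
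\]
By \eqref{lin_target} we have $PV(1)=PDV(1)=0$. Together with \eqref{extra}, this yields
\[
\|PZ'(1)\|_r+\|PDZ'(1)\|_r+\|XZ'(1)\|_r\lec\delta e .
\]
The gradient parts need not be controlled, as $Z'$ is a difference of two trajectories. Indeed, $U(1)=0$, so \eqref{diff_constr} gives
\[
\|P^\perp Z'(1)\|_r+\|P^\perp DZ'(1)\|_r\lec\delta\,e(F').
\]
Therefore $e(F')\lec\delta e+\delta e(F')$, and \eqref{claim} follows for small $\delta$.

\step{6} We conclude the proof of Proposition~\ref{prop_local}.

By Step~5, there are constants $\delta_*,C_*>0$ such that $e(0)\leq C_*\varepsilon$ and such that, whenever $\varepsilon+\|F\|_r\leq\delta_*$, we can find $F'\in\FF$ with
\[
\|F'-F\|_r\leq C_*e(F),\qquad e(F')\leq e(F)/2 .
\]
Let $(1+2C_*^2)\delta_0\leq\delta_*$. Starting from $F^{(0)}\coloneqq0$, we obtain by induction controls $F^{(j)}$ with
\[
e(F^{(j)})\leq2^{-j}C_*\varepsilon,\qquad\|F^{(j+1)}-F^{(j)}\|_r\leq2^{-j}C_*^2\varepsilon,\qquad\|F^{(j)}\|_r\leq2C_*^2\varepsilon .
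\]
They converge to some $F\in\FF$. By \eqref{diff_lip} the function $e$ is continuous, so $e(F)=0$. The forward $F$-trajectory thus solves \eqref{mhd}, starts at $(v_0,B)$, and satisfies $v(1)=v_1$ and $\eta(1)=\varphi$. Its force $f=(f_0+F)\circ\psi^{-1}$ belongs to $C([0,1];H^r)$, satisfies $\|f\|_r\lec1$, and vanishes for $t\notin J$. The support of $f(t)$ lies in $\psi(t)(\overline{\omega_0})$, which is within distance $C\varepsilon$ of $\overline{\omega_0}$. After decreasing $\delta_0$, it lies in a fixed compact subset of $\omega$.

This proves Proposition~\ref{prop_local} and Theorem~\ref{T01}, subject to the lemmas, to which we now turn.

\subsection{Construction of the return flow}\label{sec_return}

We prove Lemma~\ref{L_return}. The construction is a divergence-free variant of those in \cite{C1,G,KO}. It uses the smooth fields $Ph$ with $h\in C_c^\infty(\BB;\R^d)$, which are gradients outside $\BB$.

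We first show that, for $x\in\oO\setminus\overline\BB$, the vectors $Ph(x)$ span $\R^d$ if $x\in\Omega$, and span the tangent space to $\p\Omega$ if $x\in\p\Omega$. Let $z$ be a vector, tangent if $x\in\p\Omega$, which is orthogonal to all of them. For $g\in L^4(\Omega)$, let $q_g$ solve
\[
\Delta q_g=g-\frac1{|\Omega|}\int_\Omega g,\qquad\p_\nn q_g=0 .
\]
Since $W^{2,4}\subset C^1(\oO)$, there is $G\in L^{4/3}(\Omega)$ such that $z\cdot\na q_g(x)=\int Gg$ for all $g$. Taking $g=\Delta q$ with $q\in C_c^\infty(\Omega\setminus\{x\})$, we see that $G$ is harmonic in the connected set $\Omega\setminus\{x\}$. Taking $g=\dv h$, for which $\na q_g=h-Ph$, we get $\int G\dv h=-z\cdot Ph(x)=0$. Thus $G$ is constant in $\BB$, and hence almost everywhere in $\Omega$. It follows that $z\cdot\na q(x)=\int G\Delta q=0$ for every smooth $q$ with $\p_\nn q=0$. This forces $z=0$.

Let $\mathcal G$ be the group generated by the time-one maps of the fields $Ph$. Let $\Sigma$ be either $\Omega$ or a component of $\p\Omega$, so that $\Sigma$ is connected and invariant under $\mathcal G$. The set $\Sigma'$ of points of $\Sigma$ whose orbit meets $\omega_0$ is open in $\Sigma$. It is nonempty by the choice of $\omega_0$. If $x\in\Sigma\setminus\Sigma'$, then $x\notin\overline\BB$. By the previous paragraph and the inverse function theorem, the orbit of $x$ contains a neighbourhood of $x$ in $\Sigma$, and this neighbourhood is disjoint from $\Sigma'$. Hence $\Sigma'$ is also closed, and $\Sigma'=\Sigma$. By compactness, there are $g_1,\dots,g_M\in\mathcal G$ such that the sets $g_i^{-1}(\omega_0)$ cover $\oO$. Let $(\chi_i)$ be a subordinate partition of unity.

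The time-one map of $Ph$ is produced, on any given time interval, by $U=\mu(t)Ph$, where $\mu$ is smooth, is supported in the interior of that interval, and has integral $1$. Since $U\cdot\na U=(\na U-(\na U)^T)U+\frac12\na|U|^2$, property (i) holds on this interval with
\[
f_0\coloneqq\mu'h+(\na U-(\na U)^T)U .
\]
We concatenate finitely many such flows inside $J\coloneqq[1/4,3/4]$. We begin with the pause $I_0$. Then, for $i=1,\dots,M$ in turn, we perform $g_i$, make the pause $I_i$, and perform $g_i^{-1}$. This gives (ii) and (iii).\qed

\subsection{Trajectories near the return flow}\label{sec_traj}

\begin{proof}[Proof of Lemma~\ref{L_energy}]
Suppose first that $D^2\xi-X^2\xi=E_1+XE_2$ on a time interval containing $s$ and $t$. Set $u\coloneqq D\xi$ and $\beta\coloneqq X\xi+E_2$. As $D$ and $X$ commute, we have $Du-X\beta=E_1$ and $D\beta-Xu=DE_2$. Therefore
\[
(D\mp X)(u\pm\beta)=E_1\pm DE_2,\qquad D\xi=u .
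\]
These are transport equations with velocities $U\mp B_t$ and $U$, which are bounded in $C([0,1];\HH_r)$. By \eqref{transport},
\begin{equation}\label{energy}
\en{\xi}_t\lec\en{\xi}_s+\|E_2\|_r+\|DE_2\|_r+\Big|\int_s^t\|E_1(t')\|_r\,dt'\Big| .
\end{equation}
To obtain the lemma, we include $\TT(\xi,D\xi)$ in $E_1$ and apply Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L_exist}]
Local existence follows from the classical iteration for \eqref{mhd} (see \cite{S,Se}), the only change being that the force depends on the flow map. We recall the argument. For $v,b\in\HH_r$, the Lie bracket $v\cdot\na b-b\cdot\na v$ belongs to $\HH_{r-1}$, so it is fixed by $P$. Hence \eqref{mhd} is equivalent to
\[
\p_tz^\pm+P(z^\mp\cdot\na z^\pm)=Pf,\qquad z^\pm=v\pm b\in\HH_r .
\]
Let $I$ be a short time interval containing the initial time, and let $z^\pm\in C(I;\HH_r)$ be given. Let $\eta$ solve $\p_t\eta=\frac12(z^++z^-)\circ\eta$ with the prescribed initial value, and define $f$ by \eqref{def_traj}. With the prescribed initial values, solve
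\[
\p_t\tilde z^\pm+z^\mp\cdot\na\tilde z^\pm=Q(z^\mp,P\tilde z^\pm)+Pf .
\]
This is a transport equation with a bounded linear perturbation, so it has a solution in $C(I;H^r)$. The field $y\coloneqq P^\perp\tilde z^\pm$ satisfies $\p_ty+P^\perp(z^\mp\cdot\na y)=0$ and vanishes initially, so $y=0$ by the $L^2$ estimate.

By \eqref{transport}, the map $z^\pm\mapsto\tilde z^\pm$ preserves a ball of $C(I;\HH_r\times\HH_r)$ if $I$ is short. On this ball it is a contraction in $C(I;L^2)$. Indeed, $f_0+F$ is Lipschitz in $x$ and $\eta^{-1}$ solves a transport equation, so the forces corresponding to two inputs differ in $L^2$ by at most $C|I|$ times the distance of the inputs in $C(I;L^2)$. As for the Euler equations, the limit of the iterates is a solution which is continuous with values in $H^r$, and it is unique. The length of $I$ depends only on $\|F\|_r$ and on the $H^r$ norms of the initial values of $v$, $b$ and $\eta$. The induction equation propagates the identity $b=\eta_*B$.

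It remains to bound this solution. By \eqref{lagr_vb}, we have $\en{\theta}_s\lec\delta$. As long as $\en{\theta}_t$ stays below a small fixed constant, \eqref{wave} holds, and its last term is bounded in $H^r$ by $C(\en{\theta}_t+\delta)$. We apply \eqref{energy} with $E_2=B_t$, and Gronwall's inequality gives $\en{\theta}_t\lec\delta$. For small $\delta$ this closes the continuity argument. By \eqref{lagr_vb}, the $H^r$ norms of $v$, $b$ and $\eta$ stay bounded, and so the solution extends to $[0,1]$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L_diff}]
We fix a time and write $\psi_i=\id+\theta_i$. We have $\det(I+\na\theta_i)=1$ in $\Omega$ and $\varrho\circ\psi_i=0$ on $\p\Omega$. The linear parts of these relations are $\dv\theta_i$ and $\theta_i\cdot\nn$. Subtracting the relations for $i=1,2$, we find
\[
\|\dv\xi\|_{r-1}+\|\xi\cdot\nn\|_{H^{r-1/2}(\p\Omega)}\lec\delta\|\xi\|_r .
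\]
By Lemma~\ref{L_hodge}(i), $\|P^\perp\xi\|_r\lec\delta\|\xi\|_r$. Next, let $v_i$ be the velocity of $\theta_i$, and set
\[
y_i\coloneqq(v_i-U)\circ\psi_i=D\theta_i+U-U\circ\psi_i .
\]
Then $\|y_i\|_r\lec\delta$, and $y_2-y_1$ differs from $D\xi-\xi\cdot\na U$ by at most $C\delta\|\xi\|_r$ in $H^r$. Since $v_i-U\in\HH_r$, we have $P^\perp_{\theta_i}y_i=0$. Therefore
\[
P^\perp(y_2-y_1)=(P_0^\perp-P^\perp_{\theta_2})(y_2-y_1)-(P^\perp_{\theta_2}-P^\perp_{\theta_1})y_1 .
\]
By Lemma~\ref{L_EM}, the right side is bounded in $H^r$ by $C\delta(\|\xi\|_r+\|D\xi\|_r)$. This proves \eqref{diff_constr}.

Let $\NN'$ be the derivative of $\NN(t;\cdot)$ at $0$. Its partial derivative in $\beta$ is zero, and its partial derivative in $F$ is $P$. We claim that
\begin{equation}\label{Nprime}
\NN'(\zeta,u,0,0)=\TT(\zeta,u)\qquad\text{whenever }\zeta\in\HH_r\text{ and }w\coloneqq u-\zeta\cdot\na U\in\HH_r .
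\end{equation}
By density we may assume that $\zeta$ and $w$ are smooth. Let $\psi^\sigma$ be the flow of $\zeta$, and let $u^\sigma\coloneqq(U+\sigma w)\circ\psi^\sigma-U$. The curve $(\psi^\sigma-\id,u^\sigma)$ passes through $0$ at $\sigma=0$, with tangent $(\zeta,u)$. By Lemma~\ref{L_EM},
\[
\NN(t;\psi^\sigma-\id,u^\sigma,0,0)=\Big(P\big(f_0\circ(\psi^\sigma)^{-1}\big)+Q(U+\sigma w,U+\sigma w)\Big)\circ\psi^\sigma-DU .
\]
The derivative of the right side at $\sigma=0$ is
\[
-P(\zeta\cdot\na f_0)+2Q(w,U)+\zeta\cdot\na\big(Pf_0+Q(U,U)\big)=\TT(\zeta,u),
\]
which proves \eqref{Nprime}.

We now subtract the equations \eqref{wave} for $\theta_1$ and $\theta_2$. The term $XB_t$ cancels, and all arguments of $\NN$ are of size $\lec\delta$. By Taylor's formula,
\[
\|D^2\xi-X^2\xi-\NN'(\xi,D\xi,0,0)-PF\|_r\lec\delta(\en{\xi}+\|F\|_r).
\]
By \eqref{diff_constr}, the pair $(\xi,D\xi)$ is within $C\delta\en{\xi}$ of the pair
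\[
\big(P\xi,\ P(D\xi-\xi\cdot\na U)+(P\xi)\cdot\na U\big),
\]
to which \eqref{Nprime} applies. Since $\NN'$ and $\TT$ are bounded, \eqref{diff_eq} follows. Lemma~\ref{L_energy} then gives $\en{\xi}\lec\en{\xi}_s+\|F\|_r+\delta\en{\xi}$, and hence \eqref{diff_lip}.
\end{proof}

\subsection{The linearized Euler equations}\label{sec_lin}

We prove Lemma~\ref{L_lin}. Let $k\coloneqq r+1$. Suppose that $\alpha,G\in C([0,1];H^k)$ satisfy
\begin{equation}\label{alpha}
D\alpha+(\na U)^T\alpha=G,\qquad\alpha(0)=0,\qquad\supp G\subset\overline{\omega_0}\times J .
\end{equation}
We set
\[
w\coloneqq P\alpha,\qquad\xi(t)\coloneqq\Phi(t)_*\int_0^t\Phi(s)^*w(s)\,ds .
\]
Then $w,\xi\in C([0,1];\HH_k)$ and $D\xi=w+\xi\cdot\na U$. The operator $D+(\na U)^T$ maps $\na q$ to $\na(Dq)$, and so $PDw=P(G-(\na U)^Tw)$. Moreover, $P^\perp Dw=Q(U,w)=P^\perp(w\cdot\na U)$. Finally, the product rule gives
\[
D(\xi\cdot\na U)=(D\xi-\xi\cdot\na U)\cdot\na U+\xi\cdot\na(DU)=w\cdot\na U+\xi\cdot\na(DU).
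\]
Combining these identities, we get
\[
D^2\xi=P\big(G-(\na U)^Tw+w\cdot\na U\big)+2P^\perp(w\cdot\na U)+\xi\cdot\na(DU)=\TT(\xi,D\xi)+PF,
\]
where
\[
F\coloneqq G+\big(\na U-(\na U)^T\big)w+\xi\cdot\na f_0 .
\]
By Lemma~\ref{L_return}(i), $F\in\FF$. The initial data of $\xi$ vanish, and $D\xi(1)=w(1)$. It thus suffices to choose $\alpha$ so that $w(1)=w_1$ and $\xi(1)=\xi_1$.

Let $\hat\alpha$ solve $D\hat\alpha+(\na U)^T\hat\alpha=0$ with $\hat\alpha(1)=w_1$, so that $\|\hat\alpha\|_k\lec\|w_1\|_k$. We take
\[
\alpha\coloneqq\gamma\hat\alpha+\sum_{i=0}^M\tau_i'(t)u_i,
\]
where $u_i\in H^k$ are supported in $\overline{\omega_0}$ and are to be chosen. As $U=0$ during the pauses, \eqref{alpha} holds with $G=(D\gamma)\hat\alpha+\sum_i\tau_i''u_i$. Clearly $w(1)=w_1$. Since $\Phi(1)=\id$, and $\Phi=g_i$ on $I_i$,
\[
\xi(1)=\hat\xi+\sum_{i=0}^Mg_i^*Pu_i,\qquad\text{where }\hat\xi\coloneqq\int_0^1\Phi(s)^*P(\gamma\hat\alpha)(s)\,ds\in\HH_k .
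\]
It remains to write $y\coloneqq\xi_1-\hat\xi\in\HH_k$ as $\sum_ig_i^*Pu_i$, with $\|u_i\|_k\lec\|y\|_k$. This is a linear version of the fragmentation of volume-preserving diffeomorphisms; cf.~\cite{B}.

An element of $\KK$ which vanishes in $\BB$ vanishes identically. Hence the $L^2$ projection onto $\KK$ maps $C_c^\infty(\BB;\R^d)$ onto $\KK$. We fix a linear right inverse of this map and use it to choose $u_0\in C_c^\infty(\BB;\R^d)$ with the same projection as $y$. Then $y-Pu_0\in\HH_k$ is orthogonal to $\KK$. By Lemma~\ref{L_hodge}(ii), $y-Pu_0=\curl a$, where $a\times\nn=0$ on $\p\Omega$ and $\|a\|_{k+1}\lec\|y\|_k$. For $i\geq1$ we set
\[
u_i\coloneqq(g_i)_*\curl(\chi_ia).
\]
These fields belong to $\HH_k$, so $Pu_i=u_i$, and they are supported in $g_i(\supp\chi_i)\subset\omega_0$. As $g_0=\id$, we have $\sum_{i=0}^Mg_i^*Pu_i=Pu_0+\curl a=y$. All the operations above are bounded in $H^k$, which gives the stated estimate.\qed

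\section{The control region and boundary controls}\label{sec_compl}

We first show that the assumption on $\omega$ is necessary.

\begin{proposition}\label{prop_nec}
If $\omega$ does not meet a component $\Sigma$ of $\p\Omega$, then there is $v_1\in\HH_r$ such that $(v_1,0)$ cannot be reached from $(0,0)$ in any time.
\end{proposition}

\begin{proof}
If the initial state is $(0,0)$, then $b=0$ by \eqref{frozen}. The flow preserves $\Sigma$, and $f=0$ on $\Sigma$. By Kelvin's theorem, the circulation of $v(t)$ along every closed curve in $\Sigma$ remains zero. Take $v_1\coloneqq Pu$, where $u$ is a smooth field with nonzero circulation along some closed curve in $\Sigma$. Since $u-Pu$ is a gradient, $v_1$ has the same circulation along this curve.
\end{proof}

Next we comment on the size of the force. For fixed data and all small $T$, the number $N$ in Step~1 can be kept fixed, and \eqref{scaling} gives $\|f\|_r\leq CT^{-2}$. This order is optimal if $\varphi\neq\id$. Indeed, the energy inequality gives
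\[
\|\varphi-\id\|_{L^2}\leq\int_0^T\|v(t)\|_{L^2}\,dt\leq T\|(v_0,b_0)\|_{L^2}+T^2\max_t\|f(t)\|_{L^2},
\]
where on the torus the left side is understood in terms of the geodesic distance.

Finally, we return to the setting of \cite{KO}. There the physical domain is a subdomain $\Omega'\subset\Omega$, the controls act on $\Gamma\coloneqq\p\Omega'\cap\Omega$, and the data extend to elements of $\HH_r$. We assume that the magnetic fields have zero flux, that is, they are orthogonal to $\KK$. By \cite{KNV}, some condition on the flux is needed in general.

\begin{corollary}\label{cor_bdry}
Suppose that $\omega\coloneqq\oO\setminus\overline{\Omega'}$ is nonempty and meets each component of $\p\Omega$. Let $T>0$ and $v_0,b_0,v_1,b_1\in\HH_r$, with $b_0$ and $b_1$ orthogonal to $\KK$. Then the unforced ideal MHD system in $\Omega'$, with $v\cdot\nn=b\cdot\nn=0$ on $\p\Omega'\setminus\Gamma$, has a solution in $C([0,T];H^r(\Omega'))$ which connects $(v_0,b_0)|_{\Omega'}$ to $(v_1,b_1)|_{\Omega'}$. Its traces on $\Gamma$ are the boundary controls.
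\end{corollary}

\begin{proof}
Write $b_1-b_0=\curl a$ as in Lemma~\ref{L_hodge}(ii), and take $g_i$ and $\chi_i$ from Lemma~\ref{L_return}. For $i=1,\dots,M$ in turn, we do the following. We apply Theorem~\ref{T01} with $\varphi=g_i$. We then add $(g_i)_*\curl(\chi_ia)\in\HH_r$ to the magnetic field. This field is supported in $\omega$, so the state in $\Omega'$ does not change. We then apply Theorem~\ref{T01} with $\varphi=g_i^{-1}$. Each application is given the time $T/(2M)$ and the final velocity $v_1$. The $i$-th round adds $\curl(\chi_ia)$ to the magnetic field, so the final state is $(v_1,b_1)$. The restriction to $\Omega'$ is the required solution.
\end{proof}

\small
\begin{thebibliography}{KNV}

\bibitem[AK]{AK} V.~I.~Arnold and B.~A.~Khesin, \emph{Topological methods in hydrodynamics}, Applied Mathematical Sciences, vol.~125, Springer, New York, 1998.

\bibitem[B]{B} A.~Banyaga, \emph{The structure of classical diffeomorphism groups}, Kluwer, Dordrecht, 1997.

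\bibitem[BB]{BB} J.-P.~Bourguignon and H.~Brezis, \emph{Remarks on the Euler equation}, J.~Funct.\ Anal.~\textbf{15} (1974), 341--363.

\bibitem[C1]{C1} J.-M.~Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J.~Math.\ Pures Appl.~(9)~\textbf{75} (1996), 155--188.

\bibitem[C2]{C2} J.-M.~Coron, \emph{Control and nonlinearity}, Mathematical Surveys and Monographs, vol.~136, American Mathematical Society, Providence, RI, 2007.

\bibitem[EM]{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann.\ of Math.~(2)~\textbf{92} (1970), 102--163.

\bibitem[G]{G} O.~Glass, \emph{Exact boundary controllability of 3-D Euler equation}, ESAIM Control Optim.\ Calc.\ Var.~\textbf{5} (2000), 1--44.

\bibitem[GH1]{GH1} O.~Glass and T.~Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J.~Math.\ Pures Appl.~(9)~\textbf{93} (2010), 61--90.

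\bibitem[GH2]{GH2} O.~Glass and T.~Horsin, \emph{Prescribing the motion of a set of particles in a three-dimensional perfect fluid}, SIAM J.~Control Optim.~\textbf{50} (2012), 2726--2742.

\bibitem[Gr]{Gr} L.~M.~Graves, \emph{Some mapping theorems}, Duke Math.~J.~\textbf{17} (1950), 111--114.

\bibitem[KNV]{KNV} I.~Kukavica, M.~Novack, and V.~Vicol, \emph{Exact boundary controllability for the ideal magneto-hydrodynamic equations}, J.~Differential Equations~\textbf{318} (2022), 94--112.

\bibitem[KO]{KO} I.~Kukavica and W.~O\.za\'nski, \emph{Exact boundary controllability of the 3D incompressible ideal MHD system}, arXiv:2410.02588.

\bibitem[L]{L} J.-L.~Lions, \emph{Exact controllability for distributed systems. Some trends and some problems}, Applied and industrial mathematics (Venice, 1989), Kluwer, Dordrecht, 1991, pp.~59--84.

\bibitem[LSZ]{LSZ} J.~Liao, F.~Sueur, and P.~Zhang, \emph{Global small-time approximate null and Lagrangian controllability of the viscous non-resistive MHD system in a 3D domain with Navier type boundary conditions}, arXiv:2505.07366.

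\bibitem[M]{M} H.~K.~Moffatt, \emph{Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part~1. Fundamentals}, J.~Fluid Mech.~\textbf{159} (1985), 359--378.

\bibitem[N]{N} W.~A.~Newcomb, \emph{Lagrangian and Hamiltonian methods in magnetohydrodynamics}, Nuclear Fusion Suppl., Part~2 (1962), 451--463.

\bibitem[R]{R} M.~Rissel, \emph{Exact controllability of incompressible ideal magnetohydrodynamics in 2D}, arXiv:2306.03712.

\bibitem[RW]{RW} M.~Rissel and Y.-G.~Wang, \emph{Global exact controllability of ideal incompressible magnetohydrodynamic flows through a planar duct}, ESAIM Control Optim.\ Calc.\ Var.~\textbf{27} (2021), Paper No.~103.

\bibitem[S]{S} P.~G.~Schmidt, \emph{On a magnetohydrodynamic problem of Euler type}, J.~Differential Equations~\textbf{74} (1988), 318--335.

\bibitem[Sc]{Sc} G.~Schwarz, \emph{Hodge decomposition---a method for solving boundary value problems}, Lecture Notes in Mathematics, vol.~1607, Springer, Berlin, 1995.

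\bibitem[Se]{Se} P.~Secchi, \emph{On the equations of ideal incompressible magnetohydrodynamics}, Rend.\ Sem.\ Mat.\ Univ.\ Padova~\textbf{90} (1993), 103--119.

\end{thebibliography}
\end{document}
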